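\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\renewcommand\P{\mathbf{P}}
\newcommand\E{\mathbf{E}}
\newcommand\bu{\mathbf{u}}
\newcommand\bv{\mathbf{v}}
\newcommand\bh{\mathbf{h}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\T{\mathbb{T}}
\newcommand\OO{\mathcal{O}}
\newcommand\A{\mathcal{A}}
\newcommand\CC{\mathcal{C}}
\newcommand\D{\mathcal{D}}
\newcommand\U{\mathcal{U}}
\newcommand\N{\mathrm{N}}
\newcommand\Sg{\mathfrak{S}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fc{\mathfrak{c}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
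\newcommand\eps{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Twin primes in number fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11N05, 11R44, 11R27, 11P32}

\begin{abstract}
Let $K$ be a number field that is not a CM field and whose degree $d$ exceeds an absolute constant. We show unconditionally that the ring of integers of $K$ contains infinitely many pairs of primes $\alpha,\alpha+2$, and likewise for every other admissible difference. The number of such pairs agrees with the Hardy--Littlewood prediction up to a factor $1+O(e^{-c\sqrt d})$. The proof averages over the unit group, and combines an argument from measure rigidity with Vinogradov's method and a transference principle.
\end{abstract}

\maketitle

\section{Introduction}

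Let $K$ be a number field of degree $d$ with ring of integers $\OO$. An element of $\OO$ is \emph{prime} if it generates a nonzero prime ideal. A nonzero $h\in\OO$ is \emph{admissible} if it lies in every prime ideal of norm $2$; for example, $h=2$ is always admissible. Our subject is the following form of the twin prime problem.

\begin{question}\label{q}
Let $h$ be admissible. Are there infinitely many $\alpha\in\OO$ for which $\alpha$ and $\alpha+h$ are both prime?
\end{question}

For $K=\Q$ this is the first open case of the prime tuples conjecture of Hardy and Littlewood \cite{hl}, on which much of our picture of the local distribution of primes depends. Gallagher \cite{gallagher} derived the Poisson law for primes in short intervals from that conjecture, and Tao \cite{tao} used a quantitative version of it to prove that Erd\H{o}s's series $\sum_n(-1)^nn/p_n$ converges. Our aim is to prove part of the hypothesis behind such results, in a setting close to the original one.

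Over $\mathbb F_q[t]$, twin primes were constructed by Hall \cite{hall} for $q>3$, and Sawin and Shusterman \cite{ss} proved the asymptotic formula for suitable fixed $q$. Over $\Q$ the asymptotic formula has recently been derived from ratios conjectures \cite{lee,gwx}. In number fields, Kai \cite{kai-linear} has counted linear patterns of primes of finite complexity, a class which excludes twins. Castillo, Hall, Lemke Oliver, Pollack and Thompson \cite{chlpt} extended the Maynard--Tao sieve to show that in every number field \emph{some} difference occurs infinitely often. Their theorem does not prescribe the difference or give the expected number of pairs.

To count pairs we need a region. Write $\N$ for the absolute norm, and let $\mathcal R(X)$ be the set of $\alpha\in\OO$ with $\N\alpha\le X$ whose conjugates all have modulus at least $1$. Then $\#\mathcal R(X)\asymp X\log^rX$, where $r$ is the unit rank of $K$. Let $\pi_h(X)$ be the number of $\alpha\in\mathcal R(X)$ with $\alpha$ and $\alpha+h$ prime. Let $\kappa$ be the residue of $\zeta_K$ at $1$, and put
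$$\Sg=\Sg(h)\coloneqq\prod_{\fp\mid h}\Big(1-\frac1{\N\fp}\Big)^{-1}\prod_{\fp\nmid h}\Big(1-\frac2{\N\fp}\Big)\Big(1-\frac1{\N\fp}\Big)^{-2},$$
which is positive exactly when $h$ is admissible. The Hardy--Littlewood heuristic, carried over to number fields by Gross and Smith \cite{gs}, leads to the following prediction.

\begin{conjecture}[Hardy--Littlewood conjecture for pairs in $K$]\label{conj}
If $h$ is admissible, then $\pi_h(X)\sim\Sg(h)\,\#\mathcal R(X)/(\kappa\log X)^2$ as $X\to\infty$.
\end{conjecture}

Recall that a \emph{CM field} is a totally imaginary quadratic extension of a totally real field. For all other fields of large degree, we prove Conjecture \ref{conj} up to a small relative error.

\begin{theorem}\label{main}
There are absolute constants $d_0,c>0$ with the following property. If $K$ has degree $d\ge d_0$ and is not a CM field, and $h\in\OO$ is admissible, then
$$\limsup_{X\to\infty}\left|\frac{\pi_h(X)}{\Sg(h)\,\#\mathcal R(X)/(\kappa\log X)^2}-1\right|\le e^{-c\sqrt d}.$$
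In particular, Question \ref{q} has a positive answer for $K$.
\end{theorem}

The theorem covers every field of degree at least $d_0$ with a real embedding, such as $\Q(2^{1/d})$, with no condition on the discriminant, class number or Galois group. Prime ideals of degree greater than one contribute negligibly, so it also produces infinitely many $\alpha$ for which $\N\alpha$ and $\N(\alpha+2)$ are both rational primes.

The proof starts from the fact that if $n$ and $n+uh$ are prime and $u$ is a unit, then $n/u$ and $n/u+h$ are prime.\footnote{Rescaling by units is also behind an observation of Entin on prescribed gaps in $\mathbb F_q[t]$; see \cite[Theorem 1.4]{chlpt}.} We may therefore average over the differences $uh$ (Section \ref{red}). Only about $\log^rX$ units are available. Nevertheless we show in Section \ref{units} that, when $r$ is large, their exponential sum is at most a small constant outside a set of measure $O(X^{-19/20})$. On so small a set, Vinogradov's bilinear method controls the exponential sum over the primes (Section \ref{primes}); this is where the parity problem is overcome. On the complement, Parseval's identity would lose a factor of $\log X$. We avoid this loss in Section \ref{proof} by a transference argument.

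Several ideas here are borrowed. Playing the measure of a set of large values against Vinogradov's estimate is standard in the Goldbach--Linnik problem on two primes and several powers of two \cite{linnik,hbp,pr}, and Lemma \ref{romanov} is in the spirit of Romanoff \cite{romanoff}. Lemma \ref{step} is a finitary, archimedean variant of Host's proof \cite{host} of Rudolph's theorem \cite{rudolph} on $\times2,\times3$-invariant measures. The transference uses the sieve weights of Green and Tao \cite{gt} and the densification idea of Conlon, Fox and Zhao \cite{cfz}. The principal new ingredient is Proposition \ref{box}, which exploits the large number of archimedean places to allow a \emph{single} unit in place of a sum of several.

We now fix notation. Throughout, $K$ is not a CM field, and $r\ge d/2-1$ exceeds a large absolute constant. The letters $C,C_0,C_1,\dots$ denote absolute constants, whereas constants implied by $O(\cdot)$, $\ll$ and $\asymp$ may depend on $K$, $h$ and fixed smooth weights. Boldface letters are random variables.

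Write $K_\infty=K\otimes\R=\prod_{i=0}^rK_i$, where $K_i$ is $\R$ or $\C$ and $d_i=[K_i:\R]$, with Lebesgue measure normalized so that $\OO$ has covolume $1$. For $x\in K_\infty$ with coordinates $x^{(i)}$, put
$$|x|=\max_i|x^{(i)}|,\qquad \ell_i(x)=d_i\log|x^{(i)}|,\qquad e(x)=\exp(2\pi \sqrt{-1}\Tr x).$$
The map $\ell=(\ell_1,\dots,\ell_r)$ sends the units onto a lattice in $\R^r$, with finite kernel. Let $\OO^\vee$ be the inverse different, give $\T=K_\infty/\OO^\vee$ its Haar probability measure, and set $\widehat F(\xi)=\sum_{n\in\OO}F(n)e(n\xi)$. The \emph{denominator} of $\gamma\in K$ (or $K/\OO^\vee$) is the ideal $\fq(\gamma)=\{q\in\OO:q\gamma\in\OO^\vee\}$.

A \emph{polydisc} is a set $\D(t_0,\dots,t_r)=\{x\in K_\infty:\ell_i(x)\le-t_i\text{ for all }i\}$, and its \emph{size} is $e^{-\sum t_i}$. We use two standard facts.
\begin{itemize}
\item[(P1)] Every $x\in K_\infty^\times$ has a unit multiple whose coordinates all have modulus $\asymp(\N x)^{1/d}$. Hence $\T$ is covered by $O(1+1/v)$ translates of any polydisc of size $v$.
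\item[(P2)] A translate of a polydisc of size $v$ contains $O(1+v/\N\fa)$ points of a fractional ideal $\fa$. (Cut it into pieces whose size is a small multiple of $\N\fa$, and take norms of differences.)
\end{itemize}

\section{Reduction to an average over units}\label{red}

Put
$$Y=X^{1/d},\qquad L=\log X,\qquad\delta=\tfrac1{200},\qquad\eta_0=e^{-\delta^2\sqrt r},\qquad\eta=9\sqrt r\,\eta_0.$$
Let $\U$ be the set of units $u$ with $|u|\le Y/L$. It is closed under $u\mapsto-u$, and $\#\U$ is asymptotic to a constant multiple of $L^r$. Let $\bu$ be uniformly distributed on $\U$. Set $\theta(n)=\kappa\log\N n$ if $n$ is prime and $\theta(n)=0$ otherwise. For a function $w$ on $K_\infty$, write $w_Y(n)=w(n/Y)$.

\begin{theorem}\label{avg}
Let $w\in C_c^\infty(K_\infty^\times)$ be nonnegative, with $M\coloneqq\int w^2>0$. Then
$$\limsup_{X\to\infty}\Big|\frac1X\,\E\sum_{n\in\OO}(\theta w_Y)(n)\,(\theta w_Y)(n+\bu h)-\Sg M\Big|\le C_0\eta\,\Sg M.$$
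\end{theorem}

Let us deduce Theorem \ref{main} from this. We need the standard sieve bound
\begin{equation}\label{upper}
\#\{n\in\OO:|n|\ll Y,\ n\text{ and }n+uh\text{ prime}\}\ll X/L^2
\end{equation}
for each unit $u$ with $|u|\ll Y$; it also follows from \eqref{factor} and \eqref{corr} below with $k=2$.

Take a nonzero, nonnegative $V\in C_c^\infty((0,\infty))$. The norm one subgroup of $K_\infty^\times$ is compact modulo units, so a partition of unity gives $w$ as in Theorem \ref{avg} with $\sum_{u\in\OO^\times}w(ux)^2=V(\N x)^2$. Here $M$ is a fixed multiple of $\int V^2$. Substituting $n=u\alpha$, we have
\begin{equation}\label{unfold}
\sum_{\substack{\alpha,\ \alpha+h\text{ prime}\\|\alpha^{(i)}|\ge1\ \forall i}}V\Big(\frac{\N\alpha}X\Big)^2=\sum_{u\in\OO^\times}\ \sum_{\substack{n,\ n+uh\text{ prime}\\|n^{(i)}|\ge|u^{(i)}|\ \forall i}}w_Y(n)^2.
\end{equation}
For $u\in\U$ and large $X$, the inequalities on the right hold automatically. Any other unit that contributes has $Y/L<|u|\ll Y$. There are $o(L^r)$ of these, so by \eqref{upper} they contribute $o(XL^{r-2})$. For $u\in\U$ we have $w_Y(n+uh)=w_Y(n)+O(1/L)$, and $\theta=(1+o(1))\kappa L$ at the relevant primes. By Theorem \ref{avg} and \eqref{upper}, the sum \eqref{unfold} is therefore
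$$\frac{\Sg}{(\kappa L)^2}\,MX\,\#\U$$
with relative error at most $C_0\eta+o(1)$. Without the primality conditions, the same computation gives $(1+o(1))MX\,\#\U$. We now let $V^2$ approximate $1_{(1/2,1]}$ from above and below, and sum over dyadic ranges. Theorem \ref{main} follows, since $C_0\eta\le e^{-c\sqrt d}$ for a suitable $c>0$ and all large $d$.

\section{Proof of main theorem}\label{proof}

In this section we prove Theorem \ref{avg}, assuming one Fourier estimate which occupies the next two sections.

Let $W$ and $W'$ be the products of the rational primes up to $z$ and $z'$ respectively, where $z\le z'$, and put
$$\rho(n)=\frac{\N W}{\varphi(W\OO)}1_{(n,W)=1},\qquad\rho'(n)=\frac{\N W'}{\varphi(W'\OO)}1_{(n,W')=1}.$$
We send $X\to\infty$, then $z'\to\infty$, then $z\to\infty$. A quantity is \emph{negligible}, written $o^*(1)$, if the iterated limit superior of its absolute value is zero, and \emph{bounded} if this limit superior is finite. The symbol $o(1)$ refers to $X\to\infty$ alone. In this section implied constants are independent of $W$ and $W'$ unless indicated.

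Let $\Gamma$ be the group of units congruent to $1$ modulo $W$. For each coset $\CC$ of $\Gamma$ in $\OO^\times$, let $\bu_\CC$ be $\bu$ conditioned to lie in $\CC$. The \emph{large spectrum} is
$$\Sigma\coloneqq\{\xi\in\T:|\E\,e(\bu_\CC h\xi)|\ge\eta\text{ for some }\CC\}.$$
It is invariant under $\xi\mapsto-\xi$ and under translation by $W^{-1}\OO^\vee$. So the property that $\widehat F$ vanishes on $\Sigma$ is preserved when $F$ is multiplied by a $W$-periodic function.

\begin{proposition}\label{fourier}
For fixed $W$,
$$\lim_{z'\to\infty}\limsup_{X\to\infty}\frac1X\int_\Sigma\big|\widehat{(\theta-\rho')w_Y}(\xi)\big|^2\,d\xi=0.$$
\end{proposition}

To handle the frequencies outside $\Sigma$, we first observe that units do not concentrate in residue classes.

\begin{lemma}\label{romanov}
If $\N\fq\le X$ and $a\in\OO$, then $\P(\bu h\equiv a\bmod\fq)\ll(\log2\N\fq)^{-r}$.
\end{lemma}

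\begin{proof}
We may assume that $\N\fq$ is large. If distinct units $u,u'$ satisfy the congruence, then $\fq$ divides $h(u/u'-1)$, and taking norms gives $|\ell(u)-\ell(u')|\gg\log\N\fq$. Since $\ell(\U)$ has diameter $O(L)$, there are $O((L/\log\N\fq)^r)$ solutions in $\U$.
\end{proof}

Next we introduce a majorant for the primes. Fix a smooth $\Omega:\R\to\R$ supported in $[-1,1]$ with $\Omega(0)=1$, let $c_\Omega=\int_0^\infty(\Omega')^2$ and $R=X^{1/32}$, and put
$$\sigma(n)=\frac{\varphi(W\OO)}{\N W}\,\frac{\kappa\log R}{c_\Omega}\Big(\sum_{\substack{\fd\mid n\\(\fd,W)=1}}\mu(\fd)\,\Omega\Big(\frac{\log\N\fd}{\log R}\Big)\Big)^2,\qquad\nu=\rho\sigma.$$
For large $X$ we have $\theta\le33c_\Omega\,\nu$ on the support of $w_Y$. We abbreviate $\langle F\rangle=X^{-1}\sum_{n\in\OO}F(n)$.

\begin{lemma}[Correlation estimate]\label{lin}
Let $k\le8$, and let $\bh_1,\dots,\bh_k$ be $h$ times the sums over $k$ distinct subsets of four independent copies of $\bu$. Let $V$ lie in a fixed bounded subset of $C_c^\infty(K_\infty)$, and let $b=O(1)$ be $W$-periodic; both may depend on the units. Let each $F_j$ be one of $\rho$, $\nu+\rho$, $\nu-\rho$. Then
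$$\E\Big\langle b\,V_Y\prod_{j=1}^kF_j(\cdot+\bh_j)\Big\rangle$$
is bounded, and it is negligible if some $F_j$ is $\nu-\rho$. The same holds with $\rho'$ in place of $\nu$.
\end{lemma}

\begin{proof}
First fix values $h_j$ of the shifts. Each $F_j$ is $\rho G_j$, where $G_j$ is $1$ or $\sigma\pm1$. Expanding the squares gives $O(X^{1/2})$ sums over residue classes to moduli of norm $O_W(X^{1/2})$. The nonzero vectors of the dual lattices have length $\gg_WY^{-1/2}$, so Poisson summation and the Chinese remainder theorem give
\begin{equation}\label{factor}
\Big\langle bV_Y\prod_jF_j(\cdot+h_j)\Big\rangle=\int V\cdot\mean\Big(b\prod_j\rho(\cdot+h_j)\Big)\cdot\mean\prod_jG_j(\cdot+h_j)+o(1),
\end{equation}
where $\mean$ is the mean value of a periodic function. Estimating the divisor sums trivially, this is always $O_W(L^C)$. The $\bh_j$ fail to be distinct with probability $O(L^{-r})$, so that event contributes $o(1)$ and we discard it.

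Let $\Delta=\prod_{i<j}(h_i-h_j)\ne0$, and put
$$Z=\sum_{\fp\mid\Delta}\frac1{\N\fp},\qquad Z_W=\sum_{\fp\nmid W}\Big(\frac1{\N\fp^2}+\frac{1_{\fp\mid\Delta}}{\N\fp}\Big)\ll e^Z.$$
The first mean in \eqref{factor} is $O(e^{CZ})$, by considering each prime dividing $W$. We claim that
\begin{equation}\label{corr}
\mean\prod_j\sigma(\cdot+h_j)=1+O\big((Z_W+o(1))e^{CZ}\big),
\end{equation}
and likewise for any subset of the shifts. This is the calculation of \cite[Appendix D]{gt}. Write $e^x\Omega(x)=\int\omega(t)e^{-itx}\,dt$ with $\omega$ rapidly decreasing, and put $s_j=(1+it_j)/\log R$ and $s_j'=(1+it_j')/\log R$. Apart from the normalizing constants, the mean is the integral against $\prod_j\omega(t_j)\omega(t_j')$ of
$$\prod_{\fp\nmid W}\mean\prod_j\big(1-1_{\fp\mid n+h_j}\N\fp^{-s_j}\big)\big(1-1_{\fp\mid n+h_j}\N\fp^{-s_j'}\big).$$
Let $\zeta^W$ be $\zeta_K$ without its Euler factors at primes dividing $W$. The factor at $\fp$ above agrees with that of
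$$\prod_j\frac{\zeta^W(1+s_j+s_j')}{\zeta^W(1+s_j)\,\zeta^W(1+s_j')}$$
up to a relative error of at most $C(\N\fp^{-2}+1_{\fp\mid\Delta}\N\fp^{-1})$. We may truncate to $|t_j|,|t_j'|\le\sqrt{\log R}$, where the $j$th quotient is
$$(1+o(1))\frac{\N W}{\kappa\varphi(W\OO)}\,\frac{s_js_j'}{s_j+s_j'}.$$
As $\iint\omega(t)\omega(t')\frac{(1+it)(1+it')}{2+it+it'}\,dt\,dt'=c_\Omega$, we obtain \eqref{corr}.

Thus \eqref{factor} is $O(e^{CZ})$, and it is $O((Z_W+o(1))e^{CZ})$ if some $G_j$ is $\sigma-1$, since the main terms then cancel. It remains to average over the units. Each difference $\bh_i-\bh_j$ has norm at most $X$ and involves some copy of $\bu h$ with coefficient $\pm1$, so Lemma \ref{romanov} applies to it. By H\"older's inequality, for any absolute $C_1$ there is an absolute $C_2$ with
$$\E\,1_{\Delta\ne0}\,e^{C_1Z}\ll\sum_\fq\frac{\mu^2(\fq)}{(\log2\N\fq)^r}\prod_{\fp\mid\fq}\frac{C_2}{\N\fp},$$
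and this converges because $r$ is large. Similarly $\E\,1_{\Delta\ne0}Z_W$ is at most the tail of a convergent series, and so is negligible. Cauchy--Schwarz now proves the lemma for $\nu$.

Finally, $\rho'=\rho\sigma'$, where $\sigma'$ is the normalized indicator of coprimality to $W'/W$. For $\sigma'$ the estimate \eqref{corr} is immediate from the Chinese remainder theorem, and the rest of the argument is unchanged.
\end{proof}

Define the symmetric operator $\A F(n)=\E F(n+\bu h)$, and let $f=(\theta-\rho)w_Y$. The average in Theorem \ref{avg} is
$$\langle\rho w_Y\,\A(\rho w_Y)\rangle+2\langle f\,\A(\rho w_Y)\rangle+\langle f\,\A f\rangle.$$
For every unit $u$, the mean of $\rho(n)\rho(n+uh)$ is the part of the product $\Sg$ over $\fp\mid W$. So the first term is $\Sg M+o^*(1)$. The second is $o(1)$ by the prime number theorem \eqref{mitsui} for the modulus $W$. Our task is therefore to show that
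\begin{equation}\label{goal}
|\langle f\,\A f\rangle|\le C_0\eta\,\Sg M+o^*(1).
\end{equation}

The units need not be equidistributed modulo $W$, and to keep our constants absolute we must use a weighted seminorm. For $g\in\ell^2(\OO)$, put
$$\psi=\A\rho+\Sg,\qquad\|g\|^2=\langle\rho\psi|g|^2\rangle,\qquad\mathcal Pg=\A(\rho g)/\psi.$$
The function $\psi$ is $W$-periodic and $1/\psi=O(1)$.

\begin{lemma}\label{gap}
We have $\|\mathcal Pg\|\le\|g\|$ for all $g\in\ell^2(\OO)$. If $\widehat g$ vanishes on $\Sigma$, then $\|\mathcal Pg\|\le\eta\|g\|$.
\end{lemma}

\begin{proof}
Let $p_\CC=\P(\bu\in\CC)$ and $\A_\CC F(n)=\E F(n+\bu_\CC h)$, and let $a_\CC$ be the class of $\bu_\CC h$ modulo $W$. Then $\A(\rho g)=\sum_\CC p_\CC\,\rho(\cdot+a_\CC)\A_\CC g$. By Cauchy--Schwarz in $\CC$,
$$\|\mathcal Pg\|^2\le\sum_\CC p_\CC\big\langle\rho\,\rho(\cdot+a_\CC)|\A_\CC g|^2\big\rangle=\sum_\CC p_\CC\big\langle|\A_\CC(b_\CC g)|^2\big\rangle,$$
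where $b_\CC(n)=\sqrt{\rho(n-a_\CC)\rho(n)}$. Now $\A_\CC$ is a contraction on $\ell^2(\OO)$. If $\widehat g$ vanishes on $\Sigma$ then so does $\widehat{b_\CC g}$, and Plancherel's theorem shows that $\A_\CC$ contracts $b_\CC g$ by a factor $\eta$. Both claims follow, since $\sum_\CC p_\CC b_\CC^2=\rho\,\A\rho\le\rho\psi$.
\end{proof}

Fix a nonnegative $\tilde w\in C_c^\infty(K_\infty^\times)$ equal to $1$ near the support of $w$, and let $m=(\nu+\rho)\tilde w_Y$.

\begin{lemma}[Transference]\label{transfer}
If $F$ is real and $|F|\ll m$, then
$$|\langle f\,\A F\rangle|\le C_3\sqrt{\Sg M}\,\|\A F/\psi\|+o^*(1).$$
\end{lemma}

\begin{proof}
Since $|f|\le C(\nu+\rho)w_Y$, Cauchy--Schwarz gives
$$|\langle f\,\A F\rangle|^2\le C^2\big\langle(\nu+\rho)\psi w_Y^2\big\rangle\big\langle(\nu+\rho)(\A F)^2/\psi\big\rangle.$$
By Lemma \ref{lin} the first average is $2\langle\rho\psi w_Y^2\rangle+o^*(1)=4\Sg M+o^*(1)$. The second equals $2\|\A F/\psi\|^2+\langle D(\A F)^2\rangle$, where $D=(\nu-\rho)/\psi$. So it is enough to show that $\langle D(\A F)^2\rangle$ is negligible.

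Let $\bv,\bu_1,\bu_2,\bv_1,\bv_2$ be further independent copies of $\bu$. By the symmetry of $\U$ and a shift of the variable,
$$\langle D(\A F)^2\rangle=\E\big\langle F(\cdot+\bu h)\,F(\cdot+\bv h)\,D(\cdot+\bu h+\bv h)\big\rangle.$$
Apply Cauchy--Schwarz with the weight $m(\cdot+\bu h)$ to duplicate $\bv$. Then apply it with the weight $m(\cdot+\bv_1h)m(\cdot+\bv_2h)$ to duplicate $\bu$. Both weights have bounded average by Lemma \ref{lin}. Hence $\langle D(\A F)^2\rangle^4$ is at most a bounded multiple of
$$\E\Big\langle\prod_{i=1}^2m(\cdot+\bu_ih)\,m(\cdot+\bv_ih)\prod_{i,j=1}^2D(\cdot+\bu_ih+\bv_jh)\Big\rangle,$$
which is negligible by Lemma \ref{lin} with $k=8$.
\end{proof}

Put $g=\A f/\psi$. Lemma \ref{transfer} with $F=f$ reduces \eqref{goal} to the bound
\begin{equation}\label{goal2}
\|g\|\le C_3\eta\sqrt{\Sg M}+o^*(1).
\end{equation}
To prove it we approximate $g$ in two ways.

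First, $|\A f|\ll\tilde w_Y\A(\nu+\rho)\le\tilde w_Y(2\psi+|\A(\nu-\rho)|)$. Truncating $g$ therefore gives a real function $g_1$ with
$$|g_1|\ll\tilde w_Y,\qquad|g-g_1|\ll\tilde w_Y|\A(\nu-\rho)|/\psi.$$
By Lemma \ref{lin}, $\|g-g_1\|$ is negligible and $\|g_1\|$ is bounded. So $\|g\|$ is bounded too.

Second, let $f'$ be the function whose Fourier transform is $1_{\T\setminus\Sigma}\,\widehat{(\theta-\rho')w_Y}$, and put $g_2=\A f'/\psi$. Then $\widehat{g_2}$ vanishes on $\Sigma$, and
$$g-g_2=\A\big((\theta-\rho')w_Y-f'\big)/\psi+\A\big((\rho'-\rho)w_Y\big)/\psi.$$
The first term has negligible seminorm by Proposition \ref{fourier}, because $z'\to\infty$ before $z\to\infty$. The second has negligible seminorm by Lemma \ref{lin} for $\rho'$. Thus $\|g-g_2\|=o^*(1)$, and Lemma \ref{gap} gives
$$\|\mathcal Pg_1\|\le\|\mathcal Pg_2\|+\|g_1-g_2\|\le\eta\|g\|+o^*(1).$$

Finally, Lemma \ref{transfer} with $F=\rho g_1$ yields
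$$\|g\|^2=\langle\rho\psi g g_1\rangle+o^*(1)=\langle f\,\A(\rho g_1)\rangle+o^*(1)\le C_3\eta\sqrt{\Sg M}\,\|g\|+o^*(1).$$
This implies \eqref{goal2}. It remains to prove Proposition \ref{fourier}.

\section{Exponential sums over units}\label{units}

From now on $W$ is fixed, and implied constants may depend on it. This section establishes that the large spectrum is small in three senses.

\begin{proposition}\label{spec}
For large $X$ the following hold, uniformly in $\beta\in K_\infty$.
\begin{itemize}
\item[(i)] $\Sigma$ has measure $O(X^{-19/20})$.
\item[(ii)] If $L\le Q\le X^{1/10}$, there are $O(Q^{1/5}L^{2r})$ elements $\gamma\in K/\OO^\vee$ with $\N\fq(\gamma)\le Q$ and $\gamma+\beta\in\Sigma$.
\item[(iii)] If $\N\fq\le X$, there are $O(\N\fq\,(\log2\N\fq)^{-r})$ elements $\gamma\in K/\OO^\vee$ with $\fq(\gamma)=\fq$ and $\gamma+\beta\in\Sigma$.
\end{itemize}
\end{proposition}

The next lemma is the only place where CM fields are excluded. It relies on the six exponentials theorem \cite[Chapter II]{lang}: if $x_1,x_2\in\C$ are linearly independent over $\Q$, and so are $y_1,y_2,y_3\in\C$, then some $e^{x_iy_j}$ is transcendental.

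\begin{lemma}\label{dense}
For each $i$, the closure of $\{u^{(i)}:u\in\Gamma\}$ contains the identity component of $K_i^\times$.
\end{lemma}

\begin{proof}
Regard $K$ as a subfield of $K_i$. If $K_i=\R$, the logarithms of the positive elements of $\Gamma$ form a subgroup of $\R$ of rank $r\ge2$, which is dense.

Let $K_i=\C$, and suppose that the group $H=\{y\in\C:e^y\in\Gamma\}$, of rank $r+1$, is not dense. Then some nonzero real linear form is integral on $H$. Its kernel in $H$ is a subgroup $H_0$ of rank at least $r$, on which $\bar y=\tau y$ for a fixed $\tau$ of modulus $1$. For $y\in H_0$ both $e^y$ and $e^{\tau y}$ are algebraic. Hence $\tau$ is rational, and $\tau=\pm1$.

If $\tau=1$, the proper subfield $K\cap\R$ has unit rank $r$. It then has as many archimedean places as $K$, which forces $K$ to be a CM field.

If $\tau=-1$, there are $r-1$ independent units of modulus $1$. They generate a non-real subfield $F$ stable under complex conjugation, and they are independent of the units of $F\cap\R$. So $F\cap\R$ has unit rank at most $1$ and degree at most $4$. Then $[F:\Q]\le8$ and $r-1\le7$, a contradiction.
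\end{proof}

Fix a coset $\CC$ of $\Gamma$. A \emph{box} is a product $B=I_1\times\dots\times I_r\subset\R^r$ of half-open intervals. We normalize the volume on $\R^r$ so that the number of $u\in\CC$ with $\ell(u)\in B$ is $(1+O(1/\min|I_i|))\vol B$ whenever all $|I_i|\ge1$. Given coefficients $|c_u|\le1$, put
$$\Phi_B(\xi)=\frac1{\vol B}\sum_{u\in\CC:\ \ell(u)\in B}c_u\,e(u\xi).$$
If $B$ is partitioned into boxes $B'$, then $\Phi_B$ is the volume-weighted average of the $\Phi_{B'}$.

The following lemma says that a large value of $\Phi_B(\xi)$ nearly determines a long block of digits of one coordinate of $\xi$.

\begin{lemma}\label{step}
Let $\eps>0$, $\lambda\ge1$ and $1\le i\le r$. Let $B$ be a box with $I_i\subset[t_i,t_i+4\lambda]$ and $|I_i|\ge1$, whose other sides are sufficiently long in terms of $\lambda$. Suppose that every $u$ contributing to $\Phi_B$ has $\ell_j(u)\le t_j$ for all $j\in\{0,\dots,r\}\setminus\{i\}$. Then, within any translate of $\D(t_0,\dots,t_r)$, the set where $|\Phi_B|\ge\eps$ is covered by $O_\eps(\lambda)$ translates of the polydisc obtained by raising $t_i$ to $\inf I_i$.
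\end{lemma}

\begin{proof}
After splitting $I_i$ into $O(\lambda)$ intervals, it is enough to find $O_\eps(1)$ translates when $1\le|I_i|\le2$. Let $s=\inf I_i$, $T=e^{4\lambda}$ and $z_u=e^{-s/d_i}u^{(i)}$, so that $1\le|z_u|\le e^2$.

We claim that a disc of radius $1/T$ in $K_i$ contains $z_u$ for only $O(T^{-d_i}\vol B)$ of the $u\in\CC$ with $\ell(u)\in B$. By Lemma \ref{dense} there is a finite set $F\subset\Gamma$ with $\#F\gg T^{d_i}$ whose $i$th coordinates are $4/T$-separated and lie within $1/2$ of $1$. The products $vu$, with $v\in F$ and $z_u$ in the disc, are distinct. Their images under $\ell$ lie in the box obtained by enlarging $B$ by $O(1)$ in direction $i$ and by $O_\lambda(1)$ in the other directions. This box has volume $O(\vol B)$, which proves the claim.

Cut the given translate into $O_\eps(1)$ pieces in the coordinates $j\ne i$. By the hypothesis on $\ell_j(u)$, we can arrange that on each piece $\Phi_B$ is within $\eps/2$ of a function
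$$\Psi(\tau)=\frac1{\vol B}\sum_uc_u'\exp\big(2\pi\sqrt{-1}\Tr_{K_i/\R}(z_u\tau)\big),\qquad|c_u'|\le1.$$
Here $\tau$ is $e^{s/d_i}$ times the displacement of $\xi^{(i)}$ from the centre, so $|\tau|\le T$. Majorize the indicator of $|\tau|\le2T$ by a nonnegative function whose Fourier transform is supported in a disc of radius $1/T$. This gives
$$\int_{|\tau|\le2T}|\Psi(\tau)|^2\,d\tau\ll\frac{T^{d_i}}{(\vol B)^2}\,\#\{(u,u'):|z_u-z_{u'}|\le1/T\}\ll1.$$
Since $\Psi$ has Lipschitz constant $O(1)$, the set of $|\tau|\le T$ with $|\Psi(\tau)|\ge\eps/2$ is covered by $O_\eps(1)$ unit discs, as required.
\end{proof}

We now combine the places. The point is that a density increment can occur in only a few of the $r$ directions, so in most directions almost every slice of the box inherits the large value.

\begin{proposition}\label{box}
Let $B$ be a box whose sides $S_i=|I_i|$ are sufficiently large in terms of $K$ and $\Gamma$. Put $S=\sum S_i$, and suppose that $\max S_i\le S/\sqrt r$. Then, for any coefficients $|c_u|\le1$, the set $\{\xi\in\T:|\Phi_B(\xi)|\ge\eta_0\}$ is covered by at most $e^{4\delta S}$ translates of a polydisc of size at most $e^{-S/2}$.
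\end{proposition}

\begin{proof}
Let $b_i=\sup I_i$. By Hoeffding's inequality, the condition
\begin{equation}\label{typical}
\Big|\sum_{i=1}^r(b_i-\ell_i(u))-\frac S2\Big|\le\delta S
\end{equation}
fails for at most $(2\eta_0^2+O(1/\min S_i))\vol B$ of the units in the sum. We replace $c_u$ by $0$ for these, and must then cover the set where $|\Phi_B|\ge\eta_0/2$. By the product formula, every remaining unit satisfies
$$\ell_0(u)\le t_0\coloneqq(\tfrac12+\delta)S-\sum_{i=1}^rb_i.$$

Choose $\lambda_r$ large, then $\lambda_{r-1}$ large in terms of $\lambda_r$, and so on down to $\lambda_1$. These depend only on $K$ and $\Gamma$, and we take all $S_i$ large in terms of them. Divide each $I_i$ into equal \emph{layers} of length $\lambda_i'\in[\lambda_i,2\lambda_i]$.

\emph{The record of a frequency.} Suppose that $|\Phi_B(\xi)|\ge\eta_0/2$. We construct boxes
$$B_i=J_1\times\dots\times J_i\times I_{i+1}\times\dots\times I_r,\qquad B_0=B.$$
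The layers of $I_i$ cut $B_{i-1}$ into slices, and we let $B_i$ be a slice $B'$ maximizing $|\Phi_{B'}(\xi)|$. Thus $|\Phi_{B_i}(\xi)|\ge|\Phi_{B_{i-1}}(\xi)|$. Call a layer of $I_i$ \emph{good} if its slice $B'$ has $|\Phi_{B'}(\xi)|\ge\frac1r|\Phi_{B_{i-1}}(\xi)|$, and \emph{bad} otherwise. The slice of a good layer has $|\Phi_{B'}(\xi)|\ge\eps\coloneqq\eta_0/2r$. If $g_i$ is the proportion of good layers in $I_i$, then
$$\Big(1-\frac1r\Big)|\Phi_{B_{i-1}}(\xi)|\le g_i\,|\Phi_{B_i}(\xi)|.$$
As $|\Phi_{B_r}|\le2$, we get $\prod g_i\ge\eta_0/16$. The total length of the bad layers is therefore
\begin{equation}\label{bad}
\sum_i(1-g_i)S_i\le\frac S{\sqrt r}\log\frac{16}{\eta_0}\le\delta S.
\end{equation}
The \emph{record} of $\xi$ consists of $J_1,\dots,J_r$ and the sets of good layers. There are at most $4^{S/\lambda_r}$ records.

\emph{Covering the frequencies with a given record.} Let $x_i=\sup J_i$. Since $\Phi_{B_r}(\xi)\ne0$, some unit with $\ell(u)\in B_r$ satisfies \eqref{typical}, so
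$$t_0+\sum x_i\le2\delta S+2\sum\lambda_i.$$
By (P1), $\T$ is covered by $O_{\lambda_1}(e^{2\delta S})$ translates of $\D(t_0,x_1,\dots,x_r)$. We refine this cover by raising the $i$th parameter from $x_i$ to $b_i$, one layer at a time, for $i=r,r-1,\dots,1$ in that order. At a typical stage our frequencies are covered by translates of
$$\D(t_0,x_1,\dots,x_{i-1},t,b_{i+1},\dots,b_r),$$
and we wish to replace $t$ by $t+\lambda_i'$.

If the layer with endpoints $t+\lambda_i'$ and $t+2\lambda_i'$ exists and is good, we apply Lemma \ref{step} to its slice of $B_{i-1}$, with $\lambda=\lambda_i$. The other sides of this slice are $J_1,\dots,J_{i-1},I_{i+1},\dots,I_r$, which are long enough, and its contributing units obey the required upper bounds. So the number of translates is multiplied by $O(\lambda_i)$. Otherwise we subdivide trivially, at the cost of a factor $O(e^{\lambda_i'})$.

We end with translates of $\D(t_0,b_1,\dots,b_r)$, which has size $e^{-(1/2+\delta)S}$. By \eqref{bad}, their number, summed over all records, is
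$$\ll_{\lambda_1}4^{S/\lambda_r}\,e^{2\delta S}\,e^{\delta S}\prod_{i=1}^rO(\lambda_i)^{S_i/\lambda_i}.$$
This is at most $e^{4\delta S}$ when $\lambda_r$, and then the $S_i$, are large enough.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spec}]
We first express the average over $\U\cap\CC$ through boxes. Put $H=d\log(Y/L)\sim L$, and use the coordinates $y_i=(d_i\log(Y/L)-\ell_i)/H$ on $\R^r$. Then $\U$ corresponds to the simplex $y_i\ge0$, $\sum y_i\le1$. Take
$$c_u=1_\U(u)\exp\Big(r\sum_iy_i(u)-r\Big)\in[0,1],$$
and let $B(s)$ be the box $0\le y_i<s_i$. Let $\mathbf s_1,\dots,\mathbf s_r$ be independent with density $r^2se^{-rs}$ on $(0,\infty)$. Since $\E\,1_{\mathbf s_i>y}/\mathbf s_i=re^{-ry}$ for $y\ge0$, we have
$$\E\,\Phi_{B(\mathbf s)}(\xi)=(1+o(1))\frac{r^r}{e^r\,r!}\,\E\,e(\bu_\CC\xi).$$
As $e^rr!/r^r\le e\sqrt r$, the inequality $|\E\,e(\bu_\CC\xi)|\ge\eta$ implies $\E|\Phi_{B(\mathbf s)}(\xi)|\ge3\eta_0$.

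Call $s$ \emph{regular} if $r^{-r}\le s_i\le r^{-1/2}$ for all $i$ and $\sum s_i\ge2-\delta$. We have $\E\sum\mathbf s_i=2$ and $\P(\mathbf s_i>r^{-1/2})=(1+\sqrt r)e^{-\sqrt r}$. By Chernoff's bound and the union bound, $\mathbf s$ is irregular with probability at most $\eta_0$. Also $|\Phi_{B(s)}|\le\prod_i(1+O(1/Hs_i))$, so by dominated convergence the irregular $\mathbf s$ contribute at most $\eta_0+o(1)$. Moving a regular $s$ by $O(1/H)$ changes $\Phi_{B(s)}$ by $o(1)$.

We conclude that there is a family of $O(L^r)$ pairs $(\CC,B(s))$, with $s$ regular, such that every $\xi\in\Sigma$ has $|\Phi_{B(s)}(h\xi)|\ge\eta_0$ for one of them. These boxes satisfy the hypotheses of Proposition \ref{box}, with $S_i\asymp L$ and $S\ge(2-\delta)H$.

Multiplication by $h$ preserves the measure on $\T$. So $\Sigma$ has measure $O(L^re^{-(1/2-4\delta)(2-\delta)H})$, and (i) follows because $(1/2-4\delta)(2-\delta)>19/20$.

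For (ii), take a box in the family and an integer $k\ll L$ with $5\log Q\le S/k\le10\log Q$, and cut the box into $k^r$ congruent boxes similar to it. A value of modulus at least $\eta_0$ on the large box is inherited by one of the small boxes, whose sides are $\gg\log Q$. By Proposition \ref{box}, $h\Sigma$ is therefore covered by $O(L^{2r}Q^{40\delta})$ translates of polydiscs of size at most $Q^{-5/2}$. Suppose that $h(\gamma+\beta)$ and $h(\gamma'+\beta)$ lie in the same translate, where both denominators have norm at most $Q$. Then $h\gamma-h\gamma'$ has a representative of norm $O(Q^{-5/2})$ in $(\fq(\gamma)\fq(\gamma'))^{-1}\OO^\vee$, and this representative must vanish. So each translate accounts for at most $\N h$ values of $\gamma$. As $40\delta=1/5$, this gives (ii).

Finally, orthogonality and Lemma \ref{romanov} give
$$\sum_{\gamma\in\fq^{-1}\OO^\vee/\OO^\vee}|\E\,e(\bu_\CC h(\gamma+\beta))|^2\le\N\fq\,\max_a\P(\bu_\CC h\equiv a\bmod\fq)\ll\frac{\N\fq}{(\log2\N\fq)^r},$$
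which implies (iii).
\end{proof}

\section{Exponential sums over primes}\label{primes}

We now prove Proposition \ref{fourier}. The methods are classical, but we need exponents that do not deteriorate with $d$, so we give the arguments. In this section $A$ denotes an arbitrary fixed positive number.

We quote two results. The first is Mitsui's prime number theorem \cite{mitsui} (see also \cite{kai-mitsui}): if $\N\fq\le L^A$, $(a,\fq)=1$, and $E$ is a convex subset of $\{x\in K_\infty:|x|\ll Y\}$, then
\begin{equation}\label{mitsui}
\sum_{\substack{n\in E\\n\equiv a\bmod\fq}}\theta(n)=\frac1{\varphi(\fq)}\int_Edx+O_A(XL^{-A}).
\end{equation}
Decomposing into small cubes and evaluating a Ramanujan sum, we deduce that
\begin{equation}\label{major}
\widehat{\theta w_Y}(\gamma+\beta)=\frac{\mu(\fq)}{\varphi(\fq)}\widehat{w_Y}(\beta)+O_A(XL^{-A})
\end{equation}
whenever $\fq=\fq(\gamma)$ has norm at most $L^A$ and $|\beta|\le L^A/Y$.

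A unitary character of $K_\infty^\times$ has the form $\prod_j|x^{(j)}|^{\sqrt{-1}\,t_j}(x^{(j)}/|x^{(j)}|)^{k_j}$, with $k_j\in\{0,1\}$ at real places. We call $|t_j|+|k_j|$ its $j$th \emph{frequency}, and use the same word for the archimedean component of a Hecke character. The second result is Coleman's zero-free region \cite[Theorem 2]{coleman}. If a Hecke character modulo $\mathfrak m$ has frequencies at most $T$, with $T$ large, then its $L$-function has no zeros with
$$|\Im s|\le T,\qquad\Re s\ge1-\frac{c_K}{\max(\log\N\mathfrak m,\ (\log T)^{2/3}(\log\log T)^{1/3})},$$
apart from the possible exceptional zero of a real character. With Siegel's bound for that zero, the usual contour integration gives
\begin{equation}\label{hecke}
\sum_{\N\fa\le x}\mu(\fa)\chi(\fa)\ll_Ax(\log x)^{-A}
\end{equation}
for all unitary Hecke characters $\chi$ with $\N\mathfrak m\le(\log x)^A$ and frequencies at most $x^A$.

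We need \eqref{hecke} for elements rather than ideals. Put $U=X^{1/5}$. For a fixed fractional ideal $\fc$, a fixed $V\in C_c^\infty(K_\infty^\times)$, and a scale $P$ with $U\ll P^d\ll X$, define
\begin{equation}\label{coef}
\alpha'_b=\mu(b\fc)\,1_{\N(b\fc)>U}\,V(b/P)\qquad(b\in\fc^{-1}).
\end{equation}
Then for $\N\fq\le L^A$ and any character $\chi$ of $K_\infty^\times$ with frequencies at most $X$,
\begin{equation}\label{sw}
\sum_{b\equiv b_0\bmod\fq\fc^{-1}}\alpha'_b\,\chi(b)\ll_AP^dL^{-A}.
\end{equation}
To see this, split into classes modulo $\fq^2\fc^{-1}$. On a class where $\mu(b\fc)$ does not vanish identically, we have $b\fc=\mathfrak e\fa$ with $\mathfrak e\mid\fq$ fixed and $\fa$ ranging over the integral ideals of a ray class modulo $\mathfrak m=\fq^2\mathfrak e^{-1}$. The ideal $\fa$ determines $b$ up to a unit congruent to $1$ modulo $\mathfrak m$. Poisson summation over these units expresses the resulting weight on $\fa$ as a superposition of Hecke characters modulo $\mathfrak m$, with total mass $L^{O_A(1)}$ and with rapid decay as the archimedean component moves away from $\chi$. Now apply \eqref{hecke} with a larger value of $A$.

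Prime powers change $\widehat{\theta w_Y}$ by only $o(X^{1/2})$ in $L^2(\T)$. So in upper bounds we may work instead with $\sum_n\Lambda(n\OO)w_Y(n)e(n\xi)$. On ideals of norm exceeding $U$, Vaughan's identity reads
$$\Lambda=\big(\mu_{\le U}*\log\N-\mu_{\le U}*\Lambda_{\le U}*1\big)+(\Lambda_{>U}*1)*\mu_{>U},$$
and this splits the sum as $S_{\mathrm I}(\xi)+S_{\mathrm{II}}(\xi)$. Define
$$\Pi(\beta)=\prod_{i=0}^r(1+Y|\beta^{(i)}|)^{d_i},\qquad\hgt(\xi)=\min_{\gamma\in K}\N\fq(\gamma)\,\Pi(\xi-\gamma).$$

\begin{lemma}[Type I and Type II estimates]\label{vin}
For all $\xi\in\T$,
\begin{align}
|S_{\mathrm I}(\xi)|&\ll XL^2/\hgt(\xi)+1,\label{I}\\
|S_{\mathrm{II}}(\xi)|^2&\ll X^2L^4\big(X^{-1/5}+1/\hgt(\xi)\big).\label{II}
\end{align}
Moreover, if $\N\fq(\gamma)\le L^A$, then
\begin{equation}\label{IImean}
\int_{\Pi(\beta)\le X^{1/10}}|S_{\mathrm{II}}(\gamma+\beta)|^2\,d\beta\ll_AXL^{-A}.
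\end{equation}
\end{lemma}

\begin{proof}
We have $S_{\mathrm I}(\xi)=L\sum_{\N\fd\le U^2}\sum_{n\in\fd}V_\fd(n/Y)e(n\xi)$, with $V_\fd$ in a bounded subset of $C_c^\infty(K_\infty)$. By Poisson summation,
$$S_{\mathrm I}(\xi)\ll_AXL\sum_{\N\fd\le U^2}\frac1{\N\fd}\sum_{\gamma\in\fd^{-1}\OO^\vee}(1+Y|\xi-\gamma|)^{-A}.$$
Any two distinct $\gamma$ that occur differ by an element of norm $\gg U^{-4}$, hence of length $\gg Y^{-4/5}$. So for large $A$ all but the one nearest to $\xi$ contribute $O(1)$. The nearest occurs only when $\fq(\gamma)\mid\fd$, and \eqref{I} follows.

In $S_{\mathrm{II}}$, write the two ideal factors of $n\OO$ as $a\fc^{-1}$ and $b\fc$, where $\fc$ runs over fixed representatives of the class group and $n=ab$. For each first factor we select one $a$, balanced as in (P1). After a dyadic decomposition, $S_{\mathrm{II}}$ is a sum of $O(L)$ expressions
$$\mathcal B(\xi)=\sum_{a\in\fc}\sum_{b\in\fc^{-1}}\alpha_a\alpha'_b\,w_Y(ab)\,e(ab\xi).$$
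Here $\alpha'_b$ is as in \eqref{coef}, the coefficient $\alpha_a=O(L)$ is supported where all $|a^{(i)}|\asymp P'\coloneqq Y/P$, and $P^d,(P')^d\gg U$.

Apply Cauchy--Schwarz in $b$, expand the square, and apply Poisson summation in $b$. Writing $q$ for the difference of the two values of $a$, we get
$$|\mathcal B(\xi)|^2\ll\frac{X^2L^2}{(P')^d}\sum_{\substack{q\in\fc\\|q|\ll P'}}\ \sum_{y\in\fc\OO^\vee}(1+P|q\xi-y|)^{-2d}\ll\frac{X^2L^2}{(P')^d}\,\mathcal N,$$
where $\mathcal N$ counts the $(q,y)\in\fc\times\fc\OO^\vee$ in the convex body $|q|\le P'$, $|q\xi-y|\le1/P$. The last step holds because each translate of half this body contains at most $\mathcal N$ lattice points.

Suppose first that two of these points are linearly independent over $K$. Multiplying them by an integral basis gives $2d$ lattice points, independent over $\R$, in a bounded dilate of the body. Hence $\mathcal N$ is at most a constant times the volume, that is, $\mathcal N\ll(P'/P)^d$.

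Otherwise all the points satisfy $y=q\gamma$ for a single $\gamma\in K$; note that $q=0$ forces $y=0$. Then $q\in\fc\,\fq(\gamma)$ and $|q^{(i)}|\le2P'/(1+Y|(\xi-\gamma)^{(i)}|)$ for each $i$. By (P2), $\mathcal N\ll1+(P')^d/\hgt(\xi)$. The two cases together give \eqref{II}.

For \eqref{IImean}, cover the range of integration by $O(L^{r+1})$ polydiscs $Y|\beta^{(i)}|\le T_i$, with $T_i\ge1$ and $\prod T_i^{d_i}\ll X^{1/10}$. Rescale $\beta=\tau/Y$ and use duality. It then suffices to show, for every $A'$, that
\begin{equation}\label{dual}
\sum_{a,b}\alpha_a\alpha'_b\,e(ab\gamma)F(ab/Y)\ll_{A,A'}XL^{-A'},\qquad F(x)=w(x)\int\phi(\tau)e(x\tau)\,d\tau,
\end{equation}
whenever $\int|\phi|^2=1$ and $\phi$ is supported on $|\tau^{(i)}|\le T_i$.

Expand $F(x)=\int\tilde F(\chi)\chi(x)\,d\chi$ in characters of $K_\infty^\times$. Then $\int|\tilde F|^2\ll1$ by Plancherel's theorem. Each derivative in $x^{(i)}$ costs a factor $O(T_i)$ in the $L^2$ bound for $F$. So, with an error $O(1)$ in \eqref{dual}, we may restrict to the set $\mathcal X$ of characters whose $i$th frequency is at most $T_i'\coloneqq T_iY^{1/20}$ for all $i$. Put $T'=\prod(T_i')^{d_i}\ll X^{3/20}$.

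Split $a$ and $b$ into classes modulo $\fq(\gamma)\fc$ and $\fq(\gamma)\fc^{-1}$, on which $e(ab\gamma)$ is constant. By \eqref{sw} and Cauchy--Schwarz, each of the at most $L^{2A}$ pairs of classes contributes
$$\ll_{A''}P^dL^{-A''}\Big(\int_{\mathcal X}\Big|\sum_a\alpha_a\chi(a)\Big|^2d\chi\Big)^{1/2}$$
for any $A''\ge A$. Using a band-limited majorant as in Lemma \ref{step}, we bound the integral by $O(L^2T')$ times the number of pairs $a,a'$ with $|(a-a')^{(i)}|\ll P'/T_i'$ for all $i$. By (P2), and since $T'\ll(P')^d$, this is
$$\ll L^2T'(P')^d\big(1+(P')^d/T'\big)\ll L^2(P')^{2d}.$$
Taking $A''$ large proves \eqref{dual}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fourier}]
Choose $A$ large in terms of $r$, and then $A_1$ large in terms of $A$. Let $\mathfrak M\subset\T$ be the set of $\gamma+\beta$ with $\N\fq(\gamma)\le L^A$ and $\Pi(\beta)\le L^{A_1}$. It has measure $L^{O(1)}/X$. Expanding $\rho'$ in additive characters, we have
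$$\widehat{\rho'w_Y}(\xi)=\sum_{\substack{\gamma\in K/\OO^\vee\\\fq(\gamma)\mid W'}}\frac{\mu(\fq(\gamma))}{\varphi(\fq(\gamma))}\,\widehat{w_Y}(\xi-\gamma).$$
Combine this with \eqref{major}, the rapid decay of $\widehat{w_Y}$, and Proposition \ref{spec}(iii). We find that $\Sigma\cap\mathfrak M$ contributes
$$\ll X\sum_{\fq\nmid W'}\frac{\mu^2(\fq)\,\N\fq}{\varphi(\fq)^2(\log2\N\fq)^r}+o(X)$$
to the integral, with an implied constant independent of $W'$. The sum is at most the tail $\N\fq>z'$ of a convergent series, so it tends to zero as $z'\to\infty$.

Outside $\mathfrak M$, the integral of $|\widehat{\rho'w_Y}|^2$ is $o(X)$. It remains to show the same for $|S_{\mathrm I}|^2+|S_{\mathrm{II}}|^2$ on $\Sigma\setminus\mathfrak M$. Write $\xi=\gamma+\beta$, where $\gamma$ attains the minimum defining $\hgt(\xi)$. There are three cases.

The frequencies with $\hgt(\xi)>X^{1/10}$ contribute $O(X^{-19/20}X^{19/10}L^4)=o(X)$, by \eqref{I}, \eqref{II} and Proposition \ref{spec}(i).

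Next suppose that $\hgt(\xi)\le X^{1/10}$ and $\N\fq(\gamma)>L^A$. By \eqref{I}, \eqref{II} and Proposition \ref{spec}(ii), a dyadic range $Q/2<\N\fq(\gamma)\le Q$ with $L^A\le Q\le X^{1/10}$ contributes
$$\ll Q^{1/5}L^{2r}\int_{\Pi(\beta)\le X}\frac{X^2L^4}{Q\,\Pi(\beta)}\,d\beta\ll XL^{3r+5}Q^{-4/5}.$$
The sum over these ranges is $o(X)$, because $A$ is large.

Finally, suppose that $\N\fq(\gamma)\le L^A$ and $L^{A_1}<\Pi(\beta)\le X^{1/10}$. There are $O(L^{2A})$ choices of $\gamma$ modulo $\OO^\vee$. For each of them $S_{\mathrm I}$ contributes $O(XL^{r+5-A_1})$ by \eqref{I}, and $S_{\mathrm{II}}$ contributes $O(XL^{-3A})$ by \eqref{IImean} applied with $3A$. The total is again $o(X)$.
\end{proof}

This completes the proof of Theorem \ref{avg}, and hence of Theorem \ref{main}.

\section{Further questions}

Theorem \ref{main} stops short of Conjecture \ref{conj}, since for a fixed field its relative error does not tend to zero. The error comes from frequencies at which the exponential sum over units is smaller than $\eta$ without being $o(1)$. These include frequencies that measure the distribution of primes in boxes of volume $X^{\eps}$, so removing the error appears to need information of the strength of the density hypothesis. It would be interesting to know whether the Riemann hypothesis for Hecke $L$-functions implies Conjecture \ref{conj} for non-CM fields of moderate unit rank. We have made no effort to optimize $d_0$, and the value given by our argument is enormous.

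In a CM field, a subgroup of finite index in the units lies in the maximal real subfield. The exponential sum over units is then large along a subtorus of half the dimension, and Proposition \ref{spec}(i) fails. To treat these fields one would need to understand the primes on almost all translates of the corresponding subspace.

Analogues of the results of \cite{gallagher} and \cite{tao} would require tuples of every length. The reduction in Section \ref{red} still applies, and replaces $\alpha+h_1,\dots,\alpha+h_k$ by $n+\bu h_1,\dots,n+\bu h_k$. For $k\ge3$, however, Fourier analysis no longer controls the average, and we know of no substitute for Lemma \ref{gap}.

Lastly, the method says nothing about $K=\Q$, and so does not remove the hypothesis from Tao's theorem on Erd\H{o}s's series. One can replace the units by the integers $u$ composed of finitely many fixed primes, but a pair of primes $n,n+2u$ can then no longer be divided by $u$.

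\end{document}
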